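\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\E}{\mathbb E}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\cB}{\mathcal B}
\newcommand{\cF}{\mathcal F}
\newcommand{\cP}{\mathcal P}
\newcommand{\HS}{{\rm HS}}
\newcommand{\op}{{\rm op}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}
\title{Spin Glasses: How Much Overlap Structure\\ Survives in Infinite Volume?}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Newman and Stein proved that the overlap distribution of the infinite-volume states of a short-ranged spin glass does not depend on the sample. I show that for the edge overlap of the Gaussian Edwards--Anderson model this distribution is a single $\delta$-function, in every dimension and at every positive temperature. No assumption is made about the number of pure states. The same holds for the overlap associated with any term of a summable, centered Gaussian Hamiltonian. For these overlaps this proves the `relative weak mixing' property left open by Read, and excludes the alternative of a hidden `metasymmetry'.
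\end{abstract}

\section{Introduction}

Pick two equilibrium states of an infinite spin glass at random, and compare them. How many different answers can you get? Mean field theory suggests a whole interval of answers, with probabilities that change from one sample to the next \cite{P83}.

Stein's review \cite{S03} argues that short-ranged spin glasses cannot behave this way. At the rigorous core of the argument is a theorem of Newman and Stein \cite{NS96a}: the overlap distribution of the infinite-volume states is the same in almost every sample. That theorem does not say what the distribution is. For the many-state scenario favored in the review, the expectation stated there is a single $\delta$-function.

My purpose is to prove this collapse to a single $\delta$-function, without assuming any scenario. For the nearest-neighbor model in zero field the result concerns the edge overlap. It covers the site overlap as well once arbitrarily weak random fields are present, and covers it up to sign once arbitrarily weak couplings between all pairs are present.

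\medskip
Four questions organize the paper:

\medskip
\noindent $\bullet$ What is the infinite-volume overlap, and what was known about it?

\smallskip
\noindent $\bullet$ What can now be proved?

\smallskip
\noindent $\bullet$ Why is it true?

\smallskip
\noindent $\bullet$ Where can complexity still reside?

\section{Brief Review of Overlaps and Metastates}

\subsection{The Models}

Let $\cB$ be a translation-invariant family of finite nonempty subsets of $\Z^d$, which I call bonds. For Ising spins $\sigma_x=\pm1$, put $\sigma_b=\prod_{x\in b}\sigma_x$ and consider
\begin{equation}\label{eq:H}
-\beta{\cal H}_J(\sigma)=\sum_{b\in\cB}J_b\,\phi_b(\sigma),\qquad \phi_b=\lambda_b\sigma_b .
\end{equation}
The $J_b$ are independent standard Gaussians. The strengths $\lambda_b>0$ include the inverse temperature, and satisfy
\[
\lambda_{b+x}=\lambda_b,\qquad \sum_{b\ni0}\lambda_b<\infty .
\]
The Edwards--Anderson (EA) model \cite{EA75} has nearest-neighbor pairs as bonds and $\lambda_b=\beta$. Including single sites adds a Gaussian random field. Gibbs states are understood in the sense of the Dobrushin--Lanford--Ruelle (DLR) equations.

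\subsection{Metastates}

Finite-volume Gibbs states need not converge, so one works with a probability distribution on their limits \cite{AW90,NS96b}. Given a finite set $\Lambda\subset\cB$, a state $\pi$ and $j\in\R^\Lambda$, write $\phi=(\phi_b)_{b\in\Lambda}$ and
\[
F_\pi(j)=\log\int e^{j\cdot\phi}\,d\pi,\qquad d\pi^j=e^{j\cdot\phi-F_\pi(j)}\,d\pi .
\]
If $\pi$ is Gibbs for some couplings, then $\pi^j$ is Gibbs for those couplings increased by $j$.

A {\it metastate\/} is a measurable family $\kappa_J$ of distributions on the Gibbs states $\Gamma$ for $J$, with two properties:

\smallskip
\noindent $\bullet$ {\bf Translation covariance.} The joint law of $(J,\Gamma)$ is translation invariant.

\smallskip
\noindent $\bullet$ {\bf Coupling covariance.} For every finite $\Lambda$, let $\pi=\Gamma^{-J_\Lambda}$ be the state with the couplings in $\Lambda$ switched off. Then $J_\Lambda$ is independent of $(J_{\Lambda^c},\pi)$.

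\smallskip
\noindent The second property says that a finite change of couplings acts on $\kappa_J$ simply by reweighting each state. Subsequential limits in law of (couplings, Gibbs state), with periodic boundary conditions, have both properties \cite{AW90}.

The {\it averaged state\/} is $\rho_J=\int\Gamma\,\kappa_J(d\Gamma)$. Its decomposition collects the infinite-volume pure states that appear in the metastate. With $V_L=[-L,L)^d\cap\Z^d$, define for any finite set $b$
\begin{equation}
Q_{b,L}(\sigma,\sigma')=\frac1{|V_L|}\sum_{x\in V_L}\sigma_{b+x}\sigma'_{b+x}.
\end{equation}
If $\sigma$ and $\sigma'$ are drawn independently from $\rho_J$, the ergodic theorem gives an almost sure limit $Q_b$. Let $P_J^b$ be its distribution for fixed $J$. Taking $b$ to be a site gives the site overlap, and taking $b$ to be an edge gives the edge (or link) overlap in that direction.

\subsection{What Was Known?}

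Newman and Stein \cite{NS96a} observed that $P^b_J$ is a translation-invariant function of $J$, hence almost surely independent of $J$. This leaves room for a broad distribution. In the droplet picture \cite{FH88} there is only one pair of pure states, and the distribution is trivial. In the chaotic pairs picture \cite{NS96b,S03} there are infinitely many, and triviality was a prediction. Replica calculations also predict a $\delta$-function \cite{MPRRZ,R14}, and the question has been studied numerically \cite{B17}.

The closest rigorous work is that of Read \cite{R24}, for short-ranged mixed $p$-spin models. He showed that the overlap of pure states taken from two independently drawn Gibbs states depends only on those Gibbs states. He then proved an alternative for indecomposable metastates. Either this overlap is constant, a property he calls {\it relative weak mixing\/}, or its values are governed by a nontrivial compact group, a {\it metasymmetry\/}. He left open which case occurs.

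Recent work on excitations of ground states \cite{NS26}, and on overlaps within a single Gibbs state \cite{IS26,ALMP}, concerns different quantities and does not decide this alternative.

\section{A Sharper Constraint on Short-Ranged Spin Glasses}

\begin{theorem}\label{thm}
Let $d\ge1$, and let $\kappa_J$ be any metastate of a model (\ref{eq:H}), with averaged state $\rho_J$. For $b\in\cB$ put $q_b=\E[\rho_J(\sigma_b)^2]$.

\smallskip\noindent
{\rm(a)} The averaged state is clustering in mean square: for all $b,c\in\cB$,
\[
\lim_{L\to\infty}\frac1{|V_L|^2}\sum_{x,z\in V_L}\E\big[\Cov_{\rho_J}(\sigma_{b+x},\sigma_{c+z})^2\big]=0 .
\]
{\rm(b)} For almost every $J$ and every $b\in\cB$, $P_J^b=\delta_{q_b}$.

\smallskip\noindent
{\rm(c)} Let $\omega_J$ be any measurable choice of a Gibbs state for $J$, with no covariance assumed. Draw $(\sigma,\sigma')$ from $\rho_J\otimes\omega_J$. Then $Q_{b,L}(\sigma,\sigma')\to q_b$ in probability, for every $b\in\cB$. In particular, $q_b$ does not depend on the metastate.
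\end{theorem}

Part (b) replaces `independent of the sample' by `concentrated at one point'. It also shows that the first case of Read's alternative always holds for these overlaps, even without indecomposability. Part (c) says that no state, however it is tailored to the couplings, has an exceptional overlap with a typical one.

\begin{corollary}\label{cor1}
The following hold in every dimension and at every positive temperature.

\smallskip\noindent
{\rm(i)} In the EA model, almost all pairs of pure states drawn independently from the decomposition of $\rho_J$ have one and the same nonrandom edge overlap.

\smallskip\noindent
{\rm(ii)} In a centered Gaussian random field of any positive strength, the same is true of the site overlap.

\smallskip\noindent
{\rm(iii)} If every pair of sites is a bond, with strengths decaying as fast as you like, then the site overlap satisfies $|Q_{\{0\}}|=q$ almost surely, for a nonrandom $q$. If $\rho_J$ is spin-flip symmetric, then $P_J^{\{0\}}=\frac12(\delta_q+\delta_{-q})$.
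\end{corollary}

There is also a finite-volume statement, for the procedure used in simulations \cite{B17}.

\begin{corollary}\label{cor2}
Take two EA samples on a torus of side $N$, with equal couplings inside $V_M$ and independent couplings elsewhere. Draw one configuration from each Gibbs measure. If $N$ runs through a sequence that defines a metastate, then for every edge $b$
\[
\lim_{L\to\infty}\lim_{M\to\infty}\lim_{N\to\infty}\E\,(Q_{b,L}-q_b)^2=0 .
\]
\end{corollary}

\section{Why Is It True?}

Suppose that the overlap between two independently drawn states could fluctuate. Fix one of them, $\Gamma'$, and average the bond expectations of the other, weighting each state by its overlap with $\Gamma'$. The resulting field $y$ would be correlated with the difference between $\Gamma'$ and $\rho_J$.

We will see that this is impossible. Convexity makes $y$ stable under small changes of the couplings, even if the individual states are chaotic. Because $y$ is built from an overlap, it is nearly confined to a space of low dimension, and this turns stability into locality. Finally, gauge symmetry shows that a local function of the couplings cannot detect the difference between $\Gamma'$ and $\rho_J$.

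\subsection{Notation}

Put $V=V_L$, $n=|V|$ and $\Lambda=\{b\in\cB:b\subset V\}$. Let $\cB_0$ contain one bond from each translation class, and set $a=\sum_{b\in\cB_0}\lambda_b^2<\infty$. For translation-invariant numbers $g_b\ge0$,
\begin{equation}\label{eq:count}
\sum_{b\in\Lambda}g_b\le n\sum_{b\in\cB_0}g_b ;\qquad\text{in particular }|\phi|^2\le an .
\end{equation}
Here $|\cdot|$ is the Euclidean norm. I write $\|\cdot\|_2$ for the $L^2$ norm of a random variable, and $\|\cdot\|_\HS$, $\|\cdot\|_\op$ for the Hilbert--Schmidt and operator norms. The symbol $\preceq$ is the usual order on symmetric matrices.

Given $J$, draw $\Gamma,\Gamma',\Gamma''$ independently from $\kappa_J$, and then draw $(\sigma,\sigma')$ from $\Gamma\otimes\Gamma'$. Given only $J$, this pair has law $\rho_J\otimes\rho_J$. The symbol $\E$ averages over everything. Define vectors in $\R^\Lambda$ by
\[
m=\Gamma(\phi),\qquad m'=\Gamma'(\phi),\qquad m''=\Gamma''(\phi),\qquad \bar m=\rho_J(\phi).
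\]
For a cube $B\subset V$ and $v\in\R^\Lambda$, let $v_B=(v_b)_{b\subset B}$.

It is convenient to combine all the overlaps into one. Let
\[
R_L=n^{-1}\phi(\sigma)\cdot\phi(\sigma'),\qquad R=\limsup_{L\to\infty}R_L ,
\]
so that $|R|\le a$. By the ergodic theorem for each class of bonds and dominated convergence, $R_L\to R$ almost surely and in $L^2$, and $R$ is almost surely translation invariant. Put $K=K(\Gamma,\Gamma')=\int R\;d\Gamma\,d\Gamma'$. Applying the $L^2$ ergodic theorem in a cube $B$ of side $\ell$, and conditioning on $(J,\Gamma,\Gamma')$, gives
\begin{equation}\label{eq:erg}
\big\|K-\ell^{-d}\,m_B\cdot m'_B\big\|_2\longrightarrow0\qquad(\ell\to\infty).
\end{equation}
The left side does not depend on the position of $B$.

\subsection{Finite Changes of the Couplings}

The first lemma is a version of Read's result \cite{R24} mentioned above. Here is a direct proof for our models.

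\begin{lemma}\label{lem1}
$R=K$ almost surely.
\end{lemma}

\begin{proof}
Let $G,G'$ be the covariance matrices of $\phi$ in $\Gamma,\Gamma'$. Let $S=G+mm^T$ and $S'=G'+m'm'^T$ be the second moment matrices, and let $\bar G=\E[G\mid J]$. Then
\[
n^2\Var(R_L\mid J,\Gamma,\Gamma')=\tr(GG')+m'\cdot Gm'+m\cdot G'm\le\tr(GS')+\tr(G'S).
\]
Since $\|S\|_\HS\le\tr S\le an$, conditional independence gives
\begin{equation}\label{eq:varR}
\E\Var(R_L\mid J,\Gamma,\Gamma')\le 2a\,n^{-1}\,\E\|\bar G\|_\HS .
\end{equation}

By coupling covariance, $\bar m_b$ has a version that is smooth in $J_c$, with $\partial_c\bar m_b=\bar G_{bc}$ and with uniformly bounded first and second derivatives. Let $f$ be $\bar m_b$ minus its average over $J_c$. Gaussian integration by parts gives
\[
\E\,\bar G_{bc}^2=\E(\partial_cf)^2=\E\big[f\,(J_c\,\partial_cf-\partial_c^2f)\big]\le C\|f\|_2 .
\]
The right side tends to zero as $c$ is translated to infinity, because $\bar m_b$ is an $L^2$ limit of functions of finitely many couplings. Also $|\bar G_{bc}|\le\lambda_b\lambda_c$. Dominated convergence over pairs of classes therefore gives $\E\|\bar G\|_\HS^2=o(n^2)$. Letting $L\to\infty$ in (\ref{eq:varR}) proves the lemma.
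\end{proof}

Let $\pi,\pi'$ be $\Gamma,\Gamma'$ with the couplings in $\Lambda$ switched off. By Lemma~\ref{lem1}, $R$ is almost surely constant under $\Gamma\otimes\Gamma'$. The measure $\pi\otimes\pi'$ has the same null sets, so
\[
K(\Gamma,\Gamma')=K(\pi,\pi')\qquad\text{almost surely.}
\]

Let $\bar\kappa$ be the law of $\pi$ given $J_{\Lambda^c}$, and put $\xi=(J_{\Lambda^c},\pi')$. By coupling covariance, $J_\Lambda$ is independent of $\xi$, and $\bar\kappa$ is also the law of $\pi$ given $(J,\Gamma')$. For fixed $\xi$, define two smooth functions on $\R^\Lambda$:
\[
\bar F(j)=\int F_\pi(j)\,\bar\kappa(d\pi),\qquad X(j)=\int K(\pi,\pi')\,F_\pi(j)\,\bar\kappa(d\pi).
\]
Then, almost surely,
\begin{equation}\label{eq:y}
\bar m=\nabla\bar F(J_\Lambda),\qquad y:=\E[K\,m\mid J,\Gamma']=\nabla X(J_\Lambda).
\end{equation}
Each $F_\pi$ is convex, and the weight $K(\pi,\pi')\in[-a,a]$ does not depend on $j$. Hence
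\begin{equation}\label{eq:dom}
-a\,\nabla^2\bar F\preceq\nabla^2X\preceq a\,\nabla^2\bar F .
\end{equation}
This inequality drives the next two lemmas.

\subsection{Convexity and Stability}

Let $\gamma$ be the standard Gaussian measure on $\R^\Lambda$, and let
\[
T_tf(j)=\int f\big(e^{-t}j+\sqrt{1-e^{-2t}}\,z\big)\,\gamma(dz)
\]
be the Ornstein--Uhlenbeck semigroup. It acts on $J_\Lambda$ with $\xi$ fixed, and componentwise on vectors and matrices. I will use the standard facts
\begin{equation}\label{eq:OU}
\nabla T_tf=e^{-t}T_t\nabla f,\qquad
\frac d{dt}\int(T_tf)^2d\gamma=-2\int|\nabla T_tf|^2d\gamma,\qquad
|\nabla T_tf|^2\le\frac{T_t(f^2)}{2t}.
\end{equation}
Write
\[
H_t=\nabla T_ty=e^{-t}T_t\nabla^2X,\qquad A_t=\nabla T_t\bar m=e^{-t}T_t\nabla^2\bar F .
\]
These matrices are symmetric, and (\ref{eq:dom}) gives $\pm H_t\preceq aA_t$. The positivity used in the next proof is the one behind Hu's covariance inequality for convex functions \cite{Hu97}.

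\begin{lemma}\label{lem2}
There is a function $\delta(t)$, independent of $L$ and tending to $0$ as $t\downarrow0$, such that $\E|y-T_ty|^2\le\delta(t)\,n$.
\end{lemma}

\begin{proof}
The trace of a product of two positive semidefinite matrices is nonnegative, so
\[
a^2\|A_s\|_\HS^2-\|H_s\|_\HS^2=\tr\big[(aA_s-H_s)(aA_s+H_s)\big]\ge0 .
\]
Integrating over $s\in[0,t]$ and using (\ref{eq:OU}), we find
\[
\E|y|^2-\E|T_ty|^2\le a^2\big(\E|\bar m|^2-\E|T_t\bar m|^2\big).
\]
The left side is at least $\E|y-T_ty|^2$, because $T_t$ is self-adjoint with spectrum in $[0,1]$, where $(1-u)^2\le1-u^2$.

Let $\hat T_t$ be the semigroup acting on all the couplings. It is $T_t$ followed by a contraction, so $\|\hat T_t\bar m_b\|_2\le\|T_t\bar m_b\|_2$. By (\ref{eq:count}) we may take
\[
\delta(t)=a^2\sum_{b\in\cB_0}\big(\|\bar m_b\|_2^2-\|\hat T_t\bar m_b\|_2^2\big).
\]
Each term is at most $\lambda_b^2$ and tends to zero by strong continuity of $\hat T_t$.
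\end{proof}

The next lemma says that a small number of directions cannot carry an extensive part of $H_t$.

\begin{lemma}\label{lem3}
For all $t,\varepsilon>0$ there is a constant $C_*$, independent of $L$, such that every random orthogonal projection $\Pi$ on $\R^\Lambda$ of rank at most $k$ satisfies
\[
\E\|\Pi H_t\|_\HS^2\le C_*k+\varepsilon^2n .
\]
\end{lemma}

\begin{proof}
Let $N_k(H)$ be the maximum of $\|\Pi H\|_\HS$ over projections of rank at most $k$. It obeys the triangle inequality, and its square is the sum of the $k$ largest squared singular values of $H$. By the min--max principle, the $i$th largest eigenvalue of $H_t$, and that of $-H_t$, are each at most the $i$th largest eigenvalue of $aA_t$. Therefore
\[
N_k(H_t)^2\le2a^2N_k(A_t)^2 .
\]

Fix an integer $p$. If $b$ has diameter at most $p$, let $u_b$ be the conditional expectation of $\bar m_b$ given the couplings of the bonds contained in the $p$-neighborhood of $b$. Otherwise let $u_b=0$. Put $A'=\nabla T_tu$.

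The number of nonzero entries in each row and each column of $A'$ is bounded in terms of $p$. By (\ref{eq:OU}), each entry is at most $\max_b\lambda_b/\sqrt{2t}$ in absolute value. Thus $\|A'\|_\op\le C(p,t)$. By (\ref{eq:OU}) and (\ref{eq:count}),
\[
\E\|A_t-A'\|_\HS^2\le\frac n{2t}\sum_{b\in\cB_0}\|\bar m_b-u_b\|_2^2 .
\]
The sum tends to zero as $p\to\infty$, by martingale and dominated convergence. Since
\[
N_k(H_t)^2\le4a^2\big(k\|A'\|_\op^2+\|A_t-A'\|_\HS^2\big),
\]
it suffices to take $p$ large.
\end{proof}

\subsection{From Stability to Locality}

Let $L$ be a multiple of $\ell$, and tile $V$ by cubes $B$ of side $\ell$. Given $r$, let $J_{B^+}$ denote the couplings of the bonds contained in the $r$-neighborhood of $B$. Let $\cF_B$ be the $\sigma$-field generated by $\xi$ and $J_{B^+}$, and put $\hat y_B=\E[y_B\mid\cF_B]$.

\begin{lemma}\label{lem4}
For every $\varepsilon>0$ and every sufficiently large $\ell$, there is an $r$ such that for all multiples $L$ of $\ell$,
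\[
\sum_B\E|y_B-\hat y_B|^2\le(27a+9)\,\varepsilon^2n .
\]
\end{lemma}

\begin{proof}
Choose $t$ with $\delta(t)\le\varepsilon^2$, and take $C_*$ from Lemma~\ref{lem3}. Let $\ell$ be so large that the norm in (\ref{eq:erg}) is at most $\varepsilon$ and $C_*a/(\varepsilon\ell^d)\le\varepsilon^2$. Define
\[
M_B=\ell^{-d}\,\E[m_Bm_B^T\mid J],\qquad \hat M_B=\E[M_B\mid J_{B^+}].
\]
Both matrices are positive semidefinite, with trace at most $a$. By martingale convergence we can choose $r$ so that $\E\|M_B-\hat M_B\|_\op^2\le\varepsilon^2$. By translation covariance the same $r$ works for every $B$.

Let $\Pi_B$ be the projection onto the eigenvectors of $\hat M_B$ with eigenvalue greater than $\varepsilon$. It is $\cF_B$-measurable and has rank at most $a/\varepsilon$. Replacing $K$ by $\ell^{-d}m_B\cdot m'_B$ in (\ref{eq:y}) turns $y_B$ into $M_Bm'_B$. Hence
\[
y_B=\E\big[(K-\ell^{-d}m_B\cdot m'_B)\,m_B\mid J,\Gamma'\big]+(M_B-\hat M_B)m'_B+\hat M_Bm'_B .
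\]
We have $|m_B|^2,|m'_B|^2\le a\ell^d$. After applying $I-\Pi_B$, each of the three terms therefore has mean square at most $a\varepsilon^2\ell^d$. It follows that
\begin{equation}\label{eq:low}
\sum_B\E|(I-\Pi_B)y_B|^2\le9a\varepsilon^2n .
\end{equation}

Now decompose
\[
y_B=(I-\Pi_B)y_B+\Pi_B(y-T_ty)_B+z_B,\qquad z_B=\Pi_B(T_ty)_B .
\]
Given $\cF_B$, the projection $\Pi_B$ is fixed and the remaining couplings in $\Lambda$ are independent standard Gaussians. Apply the Gaussian Poincar\'e inequality, $\Var f\le\E|\nabla f|^2$, to each component of $z_B$ and sum over $B$. This gives
\[
\sum_B\E\big|z_B-\E[z_B\mid\cF_B]\big|^2\le\E\|\Pi H_t\|_\HS^2 ,
\]
where $\Pi=\bigoplus_B\Pi_B$, extended by zero on the bonds that lie in no tile. The rank of $\Pi$ is at most $an/(\varepsilon\ell^d)$, so Lemma~\ref{lem3} bounds the right side by $2\varepsilon^2n$.

The other two terms are bounded by (\ref{eq:low}) and Lemma~\ref{lem2}, since subtracting a conditional expectation does not increase an $L^2$ norm. The total is at most $3(9a+1+2)\varepsilon^2n$.
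\end{proof}

\subsection{Gauge Symmetry}

So far the symmetry of the coupling distribution has played no role. It enters through the following idea: conditioned on a spin configuration, Gaussian disorder is strongly log-concave, and a gauge transformation removes the dependence on that configuration. This idea is not new here. It has been used with the Brascamp--Lieb inequality in \cite{ALMP}, where earlier uses are also cited; see \cite{BM26} for a related argument. I combine it with two transport inequalities, in which $D$ denotes relative entropy.

\smallskip
\noindent $\bullet$ A law $\mu$ on $\{\pm1\}^n$ can be coupled to the uniform law $\mu_0$ so that the expected number of differing coordinates is at most $\sqrt{nD(\mu\|\mu_0)/2}$ \cite{M86}.

\smallskip
\noindent $\bullet$ If $\nu$ has density $e^{-W}$ on a Euclidean space, with $W$ smooth and $\nabla^2W\succeq I$, then any law $\mu$ can be coupled to $\nu$ with mean squared distance at most $2D(\mu\|\nu)$ \cite{T96,OV00}.

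\smallskip
Let $\cP_0$ be the joint law of couplings $j\in\R^\Lambda$ and spins $s\in\{\pm1\}^V$ with free boundary conditions:
\[
\cP_0(dj,s)=\gamma(dj)\,\frac{e^{j\cdot\phi(s)}}{Z(j)},\qquad Z(j)=\sum_se^{j\cdot\phi(s)} .
\]
Let $U$ be the sum of $\lambda_b|J_b|$ over the bonds that meet both $V$ and its complement. It depends only on $J_{\Lambda^c}$. The number of such translates of a given $b$ is $o(n)$ and is at most $|b|n$. Since $\sum_{b\in\cB_0}|b|\lambda_b=\sum_{b\ni0}\lambda_b<\infty$, we have $\E U=o(n)$.

Fix $J_{\Lambda^c}$. Draw $j$ from $\gamma$, and then draw $s$ from the restriction to $V$ of any Gibbs state for $(j,J_{\Lambda^c})$. By the DLR equations, the resulting law $\cP$ satisfies
\begin{equation}\label{eq:dens}
\cP\le e^{2U}\cP_0 .
\end{equation}

\begin{lemma}\label{lem5}
Any law $\cP$ satisfying (\ref{eq:dens}) has a coupling $((j,s),(j',s'))$ with $\cP_0$ with the following property. Suppose that for each $x\in V$ the function $f_x$ is bounded by $1$, is $1$-Lipschitz in each coupling, and depends only on the spins and bonds inside $x+[-p,p]^d$. Then
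\[
\E\sum_{x\in V}|f_x(j,s)-f_x(j',s')|\le C(p,d)\sqrt{nU}.
\]
\end{lemma}

\begin{proof}
Change variables to $\tau_b=j_bs_b$. Both $\gamma$ and $Z$ are invariant under this gauge transformation. So under $\cP_0$ the spins are uniform, and $\tau$ is independent of them, with law
\[
\nu(d\tau)\propto\exp\Big(-\tfrac12|\tau|^2+\sum_{b\in\Lambda}\lambda_b\tau_b-\log Z(\tau)\Big)\,d\tau .
\]
Since $\log Z$ is convex, the second transport inequality applies to $\nu$.

By (\ref{eq:dens}) and the chain rule for relative entropy,
\[
D\big(\cP(s\in\cdot)\,\|\,\mu_0\big)+\sum_s\cP(s)\,D\big(\cP(\tau\in\cdot\mid s)\,\|\,\nu\big)\le2U .
\]
First couple $s$ to a uniform $s'$, with at most $\sqrt{nU}$ disagreements on average. Given $(s,s')$, couple $\cP(\tau\in\cdot\mid s)$ optimally to $\tau'\sim\nu$. Then $\tau'$ is independent of $s'$, so the primed variables have law $\cP_0$. Moreover $\E|\tau-\tau'|^2\le4U$.

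If $s=s'$ in the window around $x$, the difference in $f_x$ is at most the sum of $|\tau_b-\tau'_b|$ over the bonds in that window. Otherwise it is at most $2$. Each site or bond lies in at most $(2p+1)^d$ windows, and each window contains a bounded number of bonds. Summing over $x$ and using the Cauchy--Schwarz inequality proves the claim.
\end{proof}

\subsection{Putting the Pieces Together}

\begin{proof}[Proof of Theorem~\ref{thm}]
Put $w=m'-\bar m$. The main step is to show that
\begin{equation}\label{eq:goal}
\lim_{L\to\infty}n^{-1}\,\E[y\cdot w]=0 .
\end{equation}
The limit exists. Indeed, by (\ref{eq:y}) and (\ref{eq:erg}),
\begin{align}
n^{-1}\E[y\cdot w]&=\E\big[K(\Gamma,\Gamma')\;n^{-1}m\cdot(m'-m'')\big]\nonumber\\
&\longrightarrow\E K^2-\E\big[K(\Gamma,\Gamma')K(\Gamma,\Gamma'')\big]=\E\Var(K\mid J,\Gamma).\label{eq:lim}
\end{align}

Fix $\varepsilon>0$ and choose $\ell,r$ as in Lemma~\ref{lem4}. Since $\ell^{-d}\sum_{b\subset B}\lambda_b^2\to a$, we may take $\ell$ so large that the bonds of $\Lambda$ lying in no tile satisfy $\sum\lambda_b^2\le\varepsilon^2n$. Put $g_B=\E[w_B\mid\cF_B]$. We have $|y_b|\le a\lambda_b$, $|w_b|\le2\lambda_b$ and $\E[\hat y_B\cdot w_B]=\E[\hat y_B\cdot g_B]$. Lemma~\ref{lem4} and Cauchy--Schwarz then give
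\begin{equation}\label{eq:split}
|\E[y\cdot w]|\le2a\varepsilon^2n+2\sqrt{a(27a+9)}\,\varepsilon n+\Big(a^3n\sum_B\E|g_B|^2\Big)^{1/2}.
\end{equation}

To bound the last term, fix $\xi$. Let $\cP'$ and $\bar\cP$ be the laws of $(j,s)$ obtained from the Gibbs states $(\pi')^j$ and $\int\pi^j\,\bar\kappa(d\pi)$. Both satisfy (\ref{eq:dens}). Because $g_B$ is a conditional expectation of $w_B$,
\[
\int|g_B|^2\,d\gamma=\int g_B\cdot w_B\,d\gamma=\int g_B(j)\cdot\phi_B(s)\;d(\cP'-\bar\cP).
\]
The function $g_B(j)\cdot\phi_B(s)$ involves only the $r$-neighborhood of $B$. It is bounded, and it is Lipschitz in each coupling because $|\partial_cw_b|\le2\lambda_b\lambda_c$. These bounds depend on $\ell$ but not on $\xi$ or $L$. Applying Lemma~\ref{lem5} to $\cP'$ and to $\bar\cP$, and then averaging over $\xi$, we obtain
\[
\sum_B\E|g_B|^2\le C(\ell,r)\sqrt{n\,\E U}=o(n).
\]
Divide (\ref{eq:split}) by $n$, let $L\to\infty$ through multiples of $\ell$, and then let $\varepsilon\to0$. This proves (\ref{eq:goal}).

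By (\ref{eq:lim}), $K=\E[K\mid J,\Gamma]$. By symmetry, $K=\E[K\mid J,\Gamma']$ as well. Since $\Gamma$ and $\Gamma'$ are independent given $J$, conditioning the second identity on $(J,\Gamma)$ gives $K=\E[K\mid J]$. This is a translation-invariant function of the couplings, hence a constant by ergodicity. By Lemma~\ref{lem1}, $R$ is constant, so $\Var R_L\to0$.

\smallskip
{\it Part (a).} Let $G^\rho$ be the covariance matrix of $\phi$ in $\rho_J$. Then
\[
n^2\Var(R_L\mid J)=\|G^\rho\|_\HS^2+2\,\bar m\cdot G^\rho\bar m\ge\|G^\rho\|_\HS^2 .
\]
Thus $\E\|G^\rho\|_\HS^2=o(n^2)$. This gives (a), because $\lambda_b,\lambda_c>0$ and only $o(n)$ of the translates $b+x$ and $c+x$, $x\in V$, fail to lie in $V$.

\smallskip
{\it Part (b).} Let $v_x\in[-1,1]$ be any coefficients that are independent of $\sigma$ given $J$. A quadratic form in $v$ is at most $n$ times the Hilbert--Schmidt norm of its matrix, so (a) implies
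\begin{equation}\label{eq:test}
n^{-1}\sum_{x\in V}v_x\big(\sigma_{b+x}-\rho_J(\sigma_{b+x})\big)\longrightarrow0\quad\text{in }L^2 .
\end{equation}
Taking $v_x=\sigma'_{b+x}$ shows that $Q_{b,L}-Y_L\to0$, where
\[
Y_L=n^{-1}\sum_{x\in V}\rho_J(\sigma_{b+x})\,\sigma'_{b+x}.
\]
Now apply (\ref{eq:test}) to $\sigma'$, with $v_x=\rho_J(\sigma_{b+x})$. Together with the ergodic theorem, this gives $Y_L\to q_b$ in $L^2$. Hence $Q_b=q_b$ almost surely.

\smallskip
{\it Part (c).} If $\sigma'$ is drawn from $\omega_J$, then (\ref{eq:test}) still gives $Q_{b,L}-Y_L\to0$. Approximate $\rho_J(\sigma_b)$ within $\varepsilon$ in $L^1$ by a bounded Lipschitz function of finitely many couplings. Using its translates in the definition of $Y_L$ gives a variable $Y_L^\varepsilon$ with $\E|Y_L-Y_L^\varepsilon|\le\varepsilon$, whatever the law of $\sigma'$.

For fixed $J_{\Lambda^c}$, the laws of $(j,s)$ obtained from $\omega_J$ and from $\rho_J$ both satisfy (\ref{eq:dens}). Couple them to each other through $\cP_0$, using Lemma~\ref{lem5}, and discard the $o(n)$ terms near the boundary of $V$. The two versions of $Y_L^\varepsilon$ then differ by $o(1)$ in $L^1$. By the convergence proved in (b), $\limsup_L\E|Y_L-q_b|\le2\varepsilon$ also when $\sigma'$ comes from $\omega_J$. This proves the convergence in (c).

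Finally, take $\omega_J$ to be the averaged state of a second metastate and exchange the roles of the two states. The two values of $q_b$ must agree.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor1}]
By (b) and Fubini's theorem, for almost every pair $(\alpha,\alpha')$ of pure states we have $Q_{b,L}\to q_b$ almost surely under $\alpha\otimes\alpha'$. Bounded convergence gives
\[
n^{-1}\sum_{x\in V}\langle\sigma_{b+x}\rangle_\alpha\langle\sigma_{b+x}\rangle_{\alpha'}\longrightarrow q_b ,
\]
which proves (i) and (ii).

For (iii), let $\eta_x=\sigma_x\sigma'_x$, and let $\cal I$ be the translation-invariant $\sigma$-field. Then $Q_{\{0\}}=\E[\eta_0\mid{\cal I}]$. For $x\ne0$, part (b) gives $\E[\eta_0\eta_x\mid{\cal I}]=Q_{\{0,x\}}=q_{\{0,x\}}$. Average this over $x\in V_L$. By the ergodic theorem, the left side tends to $\E[\eta_0Q_{\{0\}}\mid{\cal I}]=Q_{\{0\}}^2$, which is therefore nonrandom. Spin-flip symmetry makes the two signs of $Q_{\{0\}}$ equally likely.
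\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor2}]
Given the shared couplings, the two configurations are independent and identically distributed. The conditional probability of any spin pattern in a fixed window is a Lipschitz function of these finitely many couplings, uniformly in $N$. It converges weakly to the corresponding conditional expectation of $\rho_J$, and so it converges in $L^2$ by equicontinuity. As $M\to\infty$, martingale convergence gives the law $\rho_J\otimes\rho_J$ in the window. Now apply Theorem~\ref{thm}(b).
\end{proof}

\section{Where Can Complexity Still Reside?}

The theorem does not count pure states. There may be one pair or uncountably many. But if there are many, a typical selection of them has no hierarchy of edge overlaps: every state has the same overlap with every other. In the chaotic pairs picture, the $\delta$-function is thus a theorem for the edge overlap, and every rival picture must share it.

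The theorem also says nothing against replica symmetry breaking inside a single Gibbs state $\Gamma$, where both replicas come from the {\it same\/} draw from the metastate. It shows that any broad distribution of edge overlaps must be of that kind, and must disappear when the two states are drawn independently.

Some hypothesis beyond randomness is needed. The random field Ising ferromagnet in $d\ge3$ has distinct plus and minus states at low temperature and weak disorder \cite{BK88}. Giving each of them weight $1/2$ defines a metastate whose site overlap takes two values. Its couplings are not centered, and Lemma~\ref{lem5} fails.

Several questions remain open.

\smallskip
\noindent $\bullet$ Is the {\it site\/} overlap also trivial for strictly nearest-neighbor couplings in zero field? The proof needs a random coupling conjugate to the observable, so Corollary~\ref{cor1} reaches the site overlap only with random fields or with weak couplings at all distances.

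\smallskip
\noindent $\bullet$ In a zero-field phase with many states, does the site overlap sit at the origin, as expected in \cite{S03,R14}? I have not determined the value of $q$ in Corollary~\ref{cor1}(iii).

\smallskip
\noindent $\bullet$ How fast does the averaged state cluster? Replica field theory predicts a power law \cite{R14}, while the argument above gives no rate.

\end{document}
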